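\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[normalem]{ulem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\Omb}{\boldsymbol{\Omega}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ic}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Blow-up of small solutions of NLW]{Blow-up of small solutions of NLW on high dimensional tori}
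\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For almost every mass, the small smooth solutions of the nonlinear wave equation (NLW) on $\T^d$ are known to live longer than any power of the inverse of their size. We show that this is optimal when $d\geq 54$. Given any superpolynomial time scale, we construct one smooth nonlinearity $f(u)$, flat at the origin, such that for almost every mass there are initial data tending to zero in $\mathcal C^\infty$ whose solutions blow up before that time. We also show that, for a generic nonlinearity flat at the origin, arbitrarily small smooth data reach arbitrarily large amplitudes. The proof uses near resonances of unbounded order, which no Birkhoff normal form detects, to excite many concentrated eigenfunctions. These stay out of phase during the whole transfer of energy and then add up within a very short time.
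\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is about the lifespan of the small real solutions of
\begin{equation}\tag{NLW}\label{nlw}
u_{tt}-\Delta u+mu+f(u)=0,\qquad x\in\T^d=(\R/2\pi\Z)^d,
\end{equation}
where $m>0$ and $f\in\mathcal C^\infty(\R,\R)$ satisfies $f(0)=f'(0)=0$. A smooth initial datum $(u(0),\dot u(0))$ generates a smooth solution on a maximal interval $[0,T^*)$. If $T^*$ is finite, $u$ is unbounded on $[0,T^*)\times\T^d$ and we say that it blows up.

The equation is Hamiltonian and the quadratic part of its energy is positive. For $d=1$ the energy controls the $L^\infty$ norm, so small solutions are global. In higher dimension this argument is not available for a general $f$, and there is no dispersion to replace it. The following result of Bernier, Faou and Gr\'ebert is usually called almost global existence.

\begin{theorem}[\cite{BFG20}]\label{thm-BFG}
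Let $d\geq2$, $r\geq2$ and $s>d/2$. For almost every $m>0$ there is $s_*$ such that, if $\eps$ is small enough, a datum of size at most $\eps$ in $H^{s_*}\times H^{s_*-1}$ generates a solution whose norm in $H^s\times H^{s-1}$ stays below $2\eps$ for $t\leq\eps^{-r}$.
\end{theorem}

Such time scales had been reached before on the circle \cite{Bam03,BG06} and on Zoll manifolds \cite{BDGS07}. They are now known on every closed manifold, by the work of Bambusi, Bernier, Gr\'ebert and Imekraz \cite{BBGI25}. We refer to \cite{Del09,FM26} for other lower bounds on tori. These results leave open whether the word ``almost'' is needed, that is, whether arbitrarily small smooth data can blow up at all.

The negative results that we know are of a different nature. Small periodic solutions can blow up for some nonlinearities involving derivatives of $u$ \cite{Del98}. For Hamiltonian semilinear equations, Sobolev norms can grow through exact resonances \cite{CKSTT10}, and stability times on the circle have been shown to be sharp within a class of Hamiltonians \cite{YL26}. These last two works do not produce singularities. To our knowledge, blow-up from arbitrarily small smooth data has not been established for any equation of the form \eqref{nlw}, even for an exceptional mass. We obtain it for almost every mass, at times as short as Theorem \ref{thm-BFG} allows.

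\begin{theorem}\label{thm-blowup}
Let $d\geq54$ and let $\Theta:(0,1)\to(0,\infty)$ satisfy $\eps^r\Theta(\eps)\to\infty$ as $\eps\to0$, for every $r$. There exist $f\in\mathcal C^\infty(\R,\R)$, vanishing on $(-\infty,0]$, and a sequence $\eps_k\to0$ with the following property. For almost every $m>0$ and all $k\geq k_0(m)$, equation \eqref{nlw} has a solution, whose initial data are trigonometric polynomials, such that
$$
\|(u(0),\dot u(0))\|_{H^k\times H^{k-1}}\leq\eps_k\qquad\text{and}\qquad T^*\leq\Theta(\eps_k).
$$
\end{theorem}

Thus, under the assumptions of Theorem \ref{thm-BFG}, the time $\eps^{-r}$ cannot be replaced by $+\infty$, by $\exp(\eps^{-c})$, or even by $\eps^{-\log\log(1/\eps)}$, however many derivatives are required of the data. The same applies to the theorem of \cite{BBGI25}. The proof also shows that the blow-up persists under small perturbations of each of these data.

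The growth of $f$ at infinity is used only in the last step. The passage from small to large amplitudes is caused by the germ of $f$ at the origin, and it is generic among flat germs. We call a function flat if all its derivatives vanish at $0$.

\begin{theorem}\label{thm-generic}
Let $d\geq54$ and $f_*\in\mathcal C^\infty(\R,\R)$. Let $\mathcal F$ be the set of flat functions equal to $f_*$ outside $(-1,1)$, with the $\mathcal C^\infty$ topology. For $f$ in a dense $G_\delta$ subset of $\mathcal F$, for almost every $m>0$ and for every $k\geq1$, equation \eqref{nlw} has a smooth solution such that
$$
\|(u(0),\dot u(0))\|_{H^k\times H^{k-1}}\leq 1/k\qquad\text{and}\qquad \sup_{0\leq t<T^*}\|u(t)\|_{L^\infty}>k .
$$
\end{theorem}

One may take for instance $f_*=0$ or $f_*(u)=u^3$. We stress what is not proved. Our nonlinearities are flat, and the one in Theorem \ref{thm-blowup} grows very fast at $+\infty$. The question remains open for a polynomial or analytic $f$, and for $2\leq d\leq53$. The number $54$ comes from a convenient choice of exponents.

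Both theorems follow from a quantitative statement, Theorem \ref{main}, whose mechanism we now describe. Put $\Om_\lambda=\sqrt{\lambda+m}$, so that the mode $a\in\Z^d$ has frequency $\Om_{|a|^2}$. The non resonance conditions behind Theorem \ref{thm-BFG} concern combinations of frequencies of a fixed length. A small and rapidly oscillating nonlinearity, however, creates harmonics of very high order $n$. With the help of a bounded number of low modes we arrange that
\begin{equation}\label{resintro}
n\Om_1+\Om_{\lambda_1}+\dots+\Om_{\lambda_J}\approx\Om_E
\end{equation}
to any prescribed polynomial accuracy in $1/n$. Energy then flows directly to the eigenspace $|a|^2=E$, whose dimension is so large that a tiny energy suffices to make an eigenfunction of size one at a point. Two obstacles stand in the way.

The first is that the excited wave would destroy the oscillating source that feeds it. We shape the source as a lens, which focuses at a Diophantine distance from itself. The circle method shows that the wave is then negligible on the source.

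The second is that $f$ has to be fixed before the size of the data tends to zero. On its way up, the solution must cross amplitudes at which $f$ is much stronger than the source, and it cannot be controlled there over the time that the transfer takes. We therefore excite many eigenspaces at once, each by its own relation \eqref{resintro}, and we choose them at random. Their contributions cancel at all times except during a short final interval, in which the fixed part of $f$ has no time to act.

Several ingredients have antecedents. Flat perturbations were used by Douady \cite{Dou88} to destabilize elliptic equilibria in finite dimension; see \cite{Fay23,FPSS26} for analytic examples. There the frequencies must have different signs, whereas here they are all positive. The fact that $f(u)$ can oscillate faster than $u$ and then focus in high dimension underlies Tao's large data blow-up for wave systems with bounded nonlinearity \cite{Tao16}. Lemma \ref{lem-NR} is the Vandermonde argument of \cite{Bam03,BG06}, Lemma \ref{lem-wall} uses the test function method \cite{MP01}, and Lemma \ref{lem-theta} uses the circle method as in \cite{Bou93}.

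\section{Quantitative statement}

\subsection{Functional setting}

We write $x=(y,x')\in\T\times\T^{d-1}$ and $a=(l,p)\in\Z\times\Z^{d-1}$. Fourier coefficients are normalized by $v=\sum\hat v_ae^{\ic a\cdot x}$, and Sobolev norms are defined through them. With $\Lambda=(-\Delta+m)^{1/2}$, the Duhamel operator is
$$
\Dc F(t)=\int_0^t\Lambda^{-1}\sin\big((t-t')\Lambda\big)F(t')\,\dd t' .
$$
The mass ranges in a compact interval $I\subset(0,\infty)$, and $R$ is a large parameter. Implicit constants never depend on $R$ or on $m\in I$. The symbol $O_\Sc(\tau)$ denotes $\tau$ times a function in a bounded subset of the Schwartz space $\Sc$. We fix an even function $\chi\in\mathcal C_c^\infty((-3,3),[0,1])$ equal to $1$ on $[-2,2]$.

We shall measure solutions in the norm
$$
\|v\|_R^2=R^{2d+1}\sum_{a=(l,p)}\big\langle(l/R^3,\,p/R^2)\big\rangle^{2d}\,|\hat v_a|^2 ,\qquad \langle z\rangle^2=1+|z|^2.
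$$
Up to a constant, it is the $H^d$ norm in the {\em dilated variables} $(R^3y,R^2x')$.

\begin{lemma}\label{lem-norm}
{\rm(i)} We have $\|v\|_{L^\infty}\lesssim\|v\|_R$ and $\|\Lambda^{-1}v\|_{L^\infty}\lesssim R^{-5/2}\|v\|_R$.

{\rm(ii)} Let $F(x,v)$ be smooth with $F(x,0)=0$. Assume that its derivatives of order at most $d+1$ in $v$ and in the dilated variables are bounded by $K$ for $|v|\leq b$. If $\|v\|_{L^\infty}\leq b$, then $\|F(\cdot,v)\|_R\leq C_bK\|v\|_R$.
\end{lemma}

\begin{proof}
Both bounds in (i) follow from the Cauchy--Schwarz inequality. For the second one we use
$$
\sum_{l,p}\frac{\langle p/R^2\rangle^{-2d}}{l^2+|p|^2+m}\lesssim\sum_p\frac{\langle p/R^2\rangle^{-2d}}{\langle p\rangle}\lesssim R^{2d-4}.
$$
Assertion (ii) is Moser's estimate on the dilated torus. It follows from the chain rule and from the inequalities $\|\nabla^jv\|_{L^{2n/j}}\lesssim\|v\|_{L^\infty}^{1-j/n}\|v\|_{H^n}^{j/n}$. Their constants do not depend on the periods, as one sees by summing their $(2n/j)$-th powers over boxes of size about one.
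\end{proof}

\subsection{Non resonance condition}

We need only one property of the mass.

\begin{lemma}\label{lem-NR}
Let $N=3d+5$. There is $\kappa=\kappa(d)>0$ such that, for large $R$, the following holds for all $m$ in a set $I_R\subset I$ with $|I\setminus I_R|\leq1/R$. If $\lambda_1,\dots,\lambda_N$ are distinct integers in $[0,R^8]$ and $n\in\Z^N\setminus\{0\}$ satisfies $\max|n_i|\leq R^5$, then
\begin{equation}\tag{H}\label{H}
|n_1\Om_{\lambda_1}+\dots+n_N\Om_{\lambda_N}|\geq R^{-\kappa}.
\end{equation}
\end{lemma}

\begin{proof}
Let $F(m)=\sum n_i\Om_{\lambda_i}$. Then $F^{(j)}(m)=c_j\sum n_i\Om_{\lambda_i}(\lambda_i+m)^{-j}$ with $c_j\neq0$. The matrix $((\lambda_i+m)^{-j})_{1\leq i,j\leq N}$ is of Vandermonde type, and its inverse is bounded by a power of $R$. Hence, for some $C=C(d)$, we have $\max_{1\leq j\leq N}|F^{(j)}|\geq R^{-C}$ on $I$ and $\|F\|_{\mathcal C^{N+1}(I)}\leq R^C$.

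Cut $I$ into $O(R^{2C})$ intervals, on each of which one of these derivatives has modulus at least $R^{-C}/2$. If $|F^{(j)}|\geq\tau$ on an interval, the part of it where $|F|\leq\eta$ has measure $O((\eta/\tau)^{1/j})$. So $\{|F|<R^{-\kappa}\}$ has measure $O(R^{2C+(C-\kappa)/N})$. There are $O(R^{13N})$ functions $F$, and it remains to take $\kappa$ large.
\end{proof}

\subsection{Statement}

\begin{theorem}\label{main}
Let $d\geq54$ and $k\geq d+1$. There is $r>0$ with the following property. Let $f_0\in\mathcal C^\infty(\R,\R)$ vanish near $0$, let $A\geq1$, and let $I\subset(0,\infty)$ be a compact interval. For all small enough $\eps$ there are a function $g\in\mathcal C_c^\infty((0,\eps))$ and a measurable set $I'\subset I$ with
$$
\|g\|_{\mathcal C^k}\leq\eps,\qquad|I\setminus I'|\leq\eps,
$$
such that for every $m\in I'$, equation \eqref{nlw} with $f=f_0+g$ has a smooth solution on $[0,\eps^{-r}]$, whose initial data are trigonometric polynomials, satisfying
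$$
\|(u(0),\dot u(0))\|_{H^k\times H^{k-1}}\leq\eps\qquad\text{and}\qquad\max_{x}u(\eps^{-r},x)>A .
$$
\end{theorem}

Note that $g$ does not depend on $m$. Only the initial datum does.

\section{Application to the lifespan}

In this section we deduce Theorems \ref{thm-blowup} and \ref{thm-generic} from Theorem \ref{main}. We first show that a solution which reaches a level with positive speed blows up, provided that $f$ is steep enough above this level.

\begin{lemma}\label{lem-wall}
For every $K\geq1$ there is $\rho\in(0,1)$ with the following property. Let $m,B\in(0,K]$ and assume that
$$
f(u)\leq1-\rho^{-4}(u-B-\rho^2)_+^2\qquad\text{for all }u\in\R .
$$
Let $u$ be a smooth solution of \eqref{nlw} such that, at some point $(t_0,x_0)$,
$$
u(t_0,x_0)=\max_xu(t_0,x)=B,\quad\dot u(t_0,x_0)\geq1/K,\quad\|u(t_0)\|_{\mathcal C^2}+\|\dot u(t_0)\|_{\mathcal C^1}\leq K .
$$
Then $T^*\leq t_0+\rho$.
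\end{lemma}

\begin{proof}
Assume that $u$ is smooth up to time $t_0+\rho$. Constants in this proof depend only on $K$ and $d$. Put $\Box=\partial_t^2-\Delta$ and $v=u-B-\rho^2$, so that $(\Box+m)v\geq\rho^{-4}v_+^2-C$. For $t_0\leq t\leq t_0+\rho$, let
$$
Q=\rho^{-2}\big((t_0+\rho-t)^2-|x-x_0|^2\big)_+,\qquad\psi=Q^4 .
$$
A computation gives $\Box\psi=8(d+7)\rho^{-2}Q^3$, whence $0\leq(\Box+m)\psi\leq C\rho^{-2}Q^3$. Integrating by parts, we get
\begin{align*}
\int(\dot v\psi-v\dot\psi)\big|_{t=t_0}\,\dd x&=\iint\big(v(\Box+m)\psi-\psi(\Box+m)v\big)\\
&\leq\iint\big(C\rho^{-2}Q^3v_+-\rho^{-4}Q^4v_+^2+CQ^4\big)\leq C'\rho^{d+1}.
\end{align*}
On the ball $|x-x_0|\leq\rho$ at time $t_0$ we have $\dot v\geq1/(2K)$, $|v|\leq C\rho^2$ and $|\dot\psi|\leq8/\rho$. The left hand side is thus at least $c\rho^d-C\rho^{d+1}$, which is a contradiction for small $\rho$.
\end{proof}

\begin{definition}
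A smooth solution {\bf crosses} the level $B$ before time $T$ if $\max u(0)<B$, if $\max u(t)$ reaches $B$ at a first time $t_0<T$, and if $\dot u(t_0,x)>0$ at every $x$ where $u(t_0,x)=B$.
\end{definition}

This property is stable under small changes of $B$, of $m$, of the smooth datum in $H^d\times H^{d-1}$ and of $f$ in $\mathcal C^{d+1}$. Moreover the hypotheses of Lemma \ref{lem-wall} on $u$ hold with a locally uniform $K$. Indeed, for a small $\tau>0$ the solution exceeds $B$ at time $t_0+\tau$, and $\dot u$ has a positive lower bound on the part of $[0,t_0+\tau]\times\T^d$ where $u$ is close to $B$ or larger. On $[0,t_0+\tau]$, the solution depends continuously in $H^d\times H^{d-1}$ on the mass, the datum and the nonlinearity.

\begin{proof}[Proof of Theorem \ref{thm-blowup}]
We construct
$$
f=\sum_{k\geq d+1}(g_k-W_k),
$$
where $g_k\in\mathcal C_c^\infty((0,1))$, and where $W_k\geq0$ is smooth and vanishes on $(-\infty,B_k]$ for some $B_k\in(k,k+1)$. Each step also produces a tolerance $\tau_k>0$.

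Assume that the steps $j<k$ are done. Apply Theorem \ref{main} with $f_0=\sum_{j<k}(g_j-W_j)$, $A=k+1$ and $I=[1/k,k]$. Take $\eps=\eps_k$ so small that
$$
\eps_k\leq2^{-k}\min(1,\tau_{d+1},\dots,\tau_{k-1})\qquad\text{and}\qquad\eps_k^{-r}+1\leq\Theta(\eps_k).
$$
This gives $g_k$ and $I'$. Let $\mathcal O$ be the set of $(m,B)\in(0,\infty)\times(k,k+1)$ for which, with the nonlinearity $f_0+g_k$, some trigonometric polynomial datum of norm at most $\eps_k$ in $H^k\times H^{k-1}$ generates a solution crossing $B$ before time $\eps_k^{-r}$. This set is open.

If $m\in I'$, the solution given by Theorem \ref{main} crosses every $B\in(k,k+1)$ which is a regular value of $(t,x)\mapsto u(t,x)$. Indeed, at a first contact point $\nabla_xu=0$ and $\dot u\geq0$. By the theorems of Sard and Fubini, there is $B_k$ such that $(m,B_k)\in\mathcal O$ for almost every $m\in I'$. Choose a compact set $\Mc_k\subset I$ of such masses with $|I\setminus\Mc_k|\leq2\eps_k$.

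By compactness there are $K_k$ and $\tau_k>0$ such that, for all $m\in\Mc_k$, a crossing of $B_k$ still occurs, with the constant $K_k$, when the nonlinearity is changed by at most $\tau_k$ in $\mathcal C^{d+1}$. Let $\rho$ be given by Lemma \ref{lem-wall} for $K_k$, and choose $W_k$ as above with $W_k(u)\geq\rho^{-4}(u-B_k-\rho^2)_+^2$. This completes step $k$.

The series $\sum g_k$ converges in $\mathcal C^\infty$ and $\sum W_k$ is locally finite. So $f$ is smooth, it vanishes on $(-\infty,0]$, and $f\leq1-W_k$ for every $k$. On $(-\infty,B_k]$, it differs from the nonlinearity of step $k$ by $\sum_{j>k}g_j$, whose $\mathcal C^{d+1}$ norm is at most $\tau_k$. Until it first reaches $B_k$, a solution sees only this part of $f$. Hence, for $m\in\Mc_k$, Lemma \ref{lem-wall} provides a solution with $T^*\leq\eps_k^{-r}+1\leq\Theta(\eps_k)$. By the Borel--Cantelli lemma, almost every $m>0$ belongs to $\Mc_k$ for all large $k$.
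\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-generic}]
Let $\Mc_k(f)$ be the open set of masses for which a solution as in the statement exists. It decreases with $k$. The set of $f\in\mathcal F$ such that $|[1/k,k]\setminus\Mc_k(f)|<2^{-k}$ is open, by inner regularity of the measure and continuous dependence. It is dense by Theorem \ref{main}, applied with an arbitrarily large index, because the functions vanishing near $0$ are dense in $\mathcal F$. We conclude with the theorems of Baire and Borel--Cantelli.
\end{proof}

\section{Resonant forcing}

Since solutions may be taken independent of some variables, it suffices to prove Theorem \ref{main} for $d=54$, which we assume from now on. Implicit constants may depend on $k$, $I$, $A$ and $f_0$, but the exponents of $R$ depend only on $k$. We set
$$
y_0=\frac{\pi\sqrt2}{10},\qquad\delta(y)=\dist(y,\pi\Z),\qquad T=R^{\kappa+6k+1},\qquad M=R^{1/k}.
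$$
The initial datum will use the eigenvalue $1$ and eigenvalues in the first of the following sets. The energy will be sent to the second one:
$$
\Lc=2\Z\cap[M,2M],\qquad\Ec=2\Z\cap[y_0^2R^6,\ y_0^2R^6+R^{49/10}].
$$

\subsection{Concentrated eigenfunctions}

For $b\in\Sc(\R^{d-1})$ and an integer $E$, let
\begin{align*}
\Psi_E[b](x)&=R^{5-2d}\sum_{|a|^2=E}\chi\Big(\frac{l-y_0R^3}{R^2}\Big)b\Big(\frac p{R^2}\Big)e^{\ic a\cdot x},\\
\Sigma[b](\alpha,x)&=R^{5-2d}\sum_{a\in\Z^d}\chi\Big(\frac{l-y_0R^3}{R^2}\Big)b\Big(\frac p{R^2}\Big)e^{2\pi\ic\alpha|a|^2+\ic a\cdot x}.
\end{align*}
The second function does not depend on $E$, and
\begin{equation}\label{circle}
\Psi_E[b](x)=\int_0^1e^{-2\pi\ic\alpha E}\,\Sigma[b](\alpha,x)\,\dd\alpha .
\end{equation}

\begin{lemma}\label{lem-theta}
Uniformly for $b$ in a bounded subset of $\Sc$, $(y,x')\in\T^d$ and $j\in\{\pm1,\pm2\}$,
\begin{equation}\label{theta}
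\int_0^1|\Sigma[b](\alpha,y+jy_0,x')|\,\dd\alpha\lesssim\big(\delta(y)+R^{-1}\big)^{12}.
\end{equation}
Moreover $\|\Psi_E[b]\|_{L^\infty}\lesssim1$ and $\|\Psi_E[b]\|_R\lesssim R^3$.
\end{lemma}

\begin{proof}
Put $\tilde y=y+jy_0$. By Dirichlet's theorem, $\alpha=q'/q+\beta$ with $q'$ and $q$ coprime, $1\leq q\leq R^2$ and $|\beta|\leq1/(qR^2)$. Let $s=\langle R^4\beta\rangle$, so that $qs\leq2R^2$.

Expand $e^{2\pi\ic q'|a|^2/q}$ in characters modulo $q$. The coefficients are normalized Gauss sums, of modulus at most $(2/q)^{d/2}$. Poisson's formula then bounds $|\Sigma[b](\alpha,\tilde y,x')|$ by
$$
R^5(2/q)^{d/2}\sum_{\nu\in\Z^d}\Big|\int_{\R^d}\chi(\zeta_1)b(\zeta')e^{2\pi\ic R^4\beta|\zeta|^2+\ic\zeta\cdot X_\nu}\,\dd\zeta\Big|,
$$
where $X_\nu=R^2\big((\tilde y+4\pi y_0R^3\beta,\,x')-2\pi\nu/q\big)$. Each integral is the Schr\"odinger evolution of a Schwartz function, so it is $O(s^{-d/2}\langle X_\nu/s\rangle^{-n})$ for every $n$. The points $X_\nu/s$ form a translated lattice of mesh at least $\pi$. Therefore
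\begin{equation}\label{weyl}
|\Sigma[b](\alpha,\tilde y,x')|\lesssim R^5(qs)^{-d/2}\Big\langle\frac{R^2}s\dist\Big(\tilde y+4\pi y_0R^3\beta,\frac{2\pi}q\Z\Big)\Big\rangle^{-20}.
\end{equation}

Fix $q$ and a dyadic $S\geq1$, and consider the $\beta$ with $S\leq s<2S$. The point $\tilde y+4\pi y_0R^3\beta$ moves in an interval of length $O(S/R)$, which meets $O(qS)$ periods of $\frac{2\pi}q\Z$. Each period contributes $O(SR^{-5})$ to the integral in $\beta$ of the last factor in \eqref{weyl}. There are $O(q)$ numerators $q'$. So the pair $(q,S)$ contributes $O((qS)^{2-d/2})=O((qS)^{-25})$ to \eqref{theta}.

Let $\delta_*=\delta(y)+R^{-1}$ and $Q=c\,\delta_*^{-1/2}$, where $c$ is a small absolute constant. The pairs with $qS>Q$ contribute $O(Q^{-24})=O(\delta_*^{12})$ in total. Assume now that $qS\leq Q$. Since $jy_0/\pi$ is a quadratic irrational, $\dist(jy_0,\frac\pi q\Z)\gtrsim q^{-2}$. On the other hand
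$$
\delta(y)+4\pi y_0R^3|\beta|\lesssim S\delta_*\leq c^2q^{-2}.
$$
The distance in \eqref{weyl} is thus $\gtrsim q^{-2}$, and the bracket is $\gtrsim R^2/Q^2\gtrsim R$. For these $\alpha$ the sum is $O(R^{-15})$. This proves \eqref{theta}.

The $L^\infty$ bound follows from \eqref{circle} and \eqref{theta}. Finally, the definition of the norm gives $\|\Psi_E[b]\|_R^2\lesssim R^6\,\Psi_E[\langle\cdot\rangle^{2d}|b|^2](0)\lesssim R^6$.
\end{proof}

The profile that will appear is
$$
b_0(\xi)=\chi\Big(\tfrac12\big(y_0^2\Om_1^{-2}+y_0^2+|\xi|^2\big)\Big).
$$
It is nonnegative and equals $1$ for $|\xi|\leq1$. For each $p$ with $|p|\leq R^2$, there are $\gtrsim R^{19/10}$ integers $l>0$ such that $l^2+|p|^2\in\Ec$, and they satisfy $l=y_0R^3+O(R^{19/10})$. Hence, for an absolute constant $c_0>0$,
\begin{equation}\label{mean}
\frac1{\#\Ec}\sum_{E\in\Ec}\Psi_E[b_0](0)\geq2c_0 .
\end{equation}

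\subsection{Choice of the frequencies}

\begin{lemma}\label{lem-vdc}
For every $n\geq1$ there is $c>0$ with the following property. If $X$ is large, $X^{3/4}\leq H\leq X$ and $X^{3/2+1/120}H^{-2}\leq|t|\leq X^n$, then, uniformly in $\alpha\in\R$,
$$
\Big|\sum_{\lambda\in2\Z\cap[X,X+H]}e^{\ic(t\Om_\lambda+\alpha\lambda)}\Big|\lesssim HX^{-c}.
$$
\end{lemma}

\begin{proof}
We use van der Corput's estimate \cite[Theorems 5.9, 5.11, 5.13]{Tit86} in the following form. If $j\geq2$ and a real function satisfies $|F^{(j)}|\asymp\tau$ on an interval of length $H\geq1$, then the sum of $e^{\ic F}$ over the integers of this interval is
$$
\lesssim H\big(\tau^{\sigma_j}+(H^2\tau)^{-\sigma_j}\big),\qquad\sigma_j=1/(2^j-2).
$$
Here $\tau=|t|X^{1/2-j}$. Take the least $j\geq2$ such that $\tau\leq X^{-1/4}$. It is bounded in terms of $n$. If $j=2$ then $H^2\tau\geq X^{1/120}$ by assumption. Otherwise $\tau>X^{-5/4}$, and $H^2\tau\geq X^{1/4}$.
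\end{proof}

We shall use $P$ blocks of $J$ low eigenvalues $\lambda_{ij}$. We write $\Omb=(\Om_{\lambda_{ij}})\in\R^{P\times J}$. We denote by $\one_i\in\Z^{P\times J}$ the indicator of the $i$-th block, and by $|\ell|$ the $\ell^1$ norm of $\ell\in\Z^{P\times J}$. The next proposition creates one resonance for each block, and no other.

\begin{proposition}\label{prop-freq}
There are $c>0$ and an integer $J\geq24d$, divisible by $4$, both depending only on $k$, such that the following holds with $P=\lceil R^{1/(kJ^3)}\rceil$. For large $R$ and $m\in I_R$, there are $E_i\in\Ec$, $n_i\in2\Z$ and $\lambda_{ij}\in\Lc$, for $1\leq i\leq P$ and $1\leq j\leq J$, such that:
\begin{itemize}
\item[(a)] $|n_i\Om_1+\one_i\cdot\Omb-\Om_{E_i}|\leq T^{-2}$ for every $i$;
\item[(b)] $|n\Om_1+\ell\cdot\Omb-\Om_E|\geq\frac14R^{-\kappa}$ for $|\ell|\leq3dJ$ and all integers $|n|\leq R^4$ and $2M<E\leq R^8$, unless $(\ell,n,E)=(\one_i,n_i,E_i)$ for some $i$;
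\item[(c)] $\big|\frac1P\sum_ie^{\ic(t\Om_{E_i}+\alpha E_i)}\big|\leq R^{-c}$ for $R^{-3/4}\leq|t|\leq2T$ and $\alpha\in\R$;
\item[(d)] $\frac1P\sum_i\Psi_{E_i}[b_0](0)\geq c_0$.
\end{itemize}
\end{proposition}

\begin{proof}
\uline{{\em Existence of resonances}}. Let $\lambda_1,\lambda_2,\dots$ be independent and uniform in $\Lc$. Lemma \ref{lem-vdc} with $X=H=M$ gives $c'=c'(k)>0$ such that
$$
\big|\mathbb E\exp(\ic\pi n\Om_{\lambda_1}/\Om_1)\big|\leq R^{-c'}\qquad\text{for }1\leq n\leq T^3 .
$$
By the Erd\H os--Tur\'an inequality \cite[Ch.~2, Theorem 2.5]{KN74}, the law of the sum $\Om_{\lambda_1}+\dots+\Om_{\lambda_{J'}}$ modulo $2\Om_1$ has discrepancy $O(T^{-3}+R^{-c'J'}\log T)$. So there is $J_0=J_0(k)$ such that, for $J'\geq J_0$ and uniformly in $\theta\in\R$,
\begin{equation}\label{equi}
\mathbb P\Big(\dist\Big(\sum_{j\leq J'}\Om_{\lambda_j}-\theta,\ 2\Om_1\Z\Big)\leq T^{-2}\Big)=\frac{T^{-2}}{\Om_1}\big(1+O(T^{-1})\big).
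\end{equation}

Fix a multiple $J$ of $4$ with $J\geq(24d+2)J_0$. Independently for each $i$, draw $E_i$ uniformly in $\Ec$. Then draw $(\lambda_{ij})_j$ uniformly among the elements of $\Lc^J$ for which (a) holds with some even $n_i$. Such elements exist by \eqref{equi}, and $n_i=O(R^3)$. By \eqref{equi} and Bayes' formula, we also have the following domination:
\begin{equation}\label{dom}
\begin{array}{c}
\text{given $E_i$, any family of at most $J-J_0$ of the $\lambda_{ij}$}\\
\text{has a law bounded by twice the uniform law.}
\end{array}
\end{equation}
We show that (b), (c) and (d) hold with probability tending to $1$. Since $P^2=o(\#\Ec)$, the $E_i$ are distinct with probability tending to $1$.

\medskip\noindent
\uline{{\em Absence of other resonances}}. Fix $\ell$ with $|\ell|\leq3dJ$. In each block, at least half of the entries of $\ell$ lie in $[-6d,6d]$. So some value $z_i$ in this range is taken at least $J_0$ times in block $i$. Put $\ell'=\ell-\sum z_i\one_i$. At most $3dJ$ blocks meet the support of $\ell$, and on the other ones $z_i$ and $\ell'$ vanish. If the inequality in (b) fails, then (a) gives
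\begin{equation}\label{bad}
\Big|n'\Om_1+\ell'\cdot\Omb+\sum_iz_i\Om_{E_i}-\Om_E\Big|\leq\tfrac13R^{-\kappa},
\end{equation}
where $n'=n-\sum z_in_i$ satisfies $|n'|\leq2R^4$.

If $\ell'=0$, then $\sum|z_i|\leq3d$, and \eqref{H} forces the combination in \eqref{bad} to be trivial. When the $E_i$ are distinct, this means that $(\ell,n,E)=(\one_i,n_i,E_i)$ for some $i$.

If $\ell'\neq0$, consider the event that \eqref{bad} holds for some $|n'|\leq2R^4$ and some $2M<E\leq R^8$. Given the $E_i$, it depends only on the $\lambda_{ij}$ with $\ell'_{ij}\neq0$. Fix all of these but one. Two distinct values $\lambda,\lambda'$ of the remaining one cannot both realize the event. Indeed, by subtraction we would get
$$
\big|\ell'_{ij}(\Om_\lambda-\Om_{\lambda'})+(n'-n'')\Om_1-\Om_E+\Om_{E'}\big|\leq\tfrac23R^{-\kappa}.
$$
This combination is not trivial because $1<\lambda\leq2M<E,E'$, so it contradicts \eqref{H}. As $\ell'$ has at least $J_0$ zero entries in each block, \eqref{dom} shows that the event has probability at most $2^{3dJ}/\#\Lc\lesssim M^{-1}$. The number of vectors $\ell$ is at most $(2PJ+1)^{3dJ}\lesssim M^{1/2}$. Hence (b) holds with probability tending to $1$.

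\medskip\noindent
\uline{{\em Dephasing}}. Apply Lemma \ref{lem-vdc} with $X=y_0^2R^6$ and $H=R^{49/10}$, for which $X^{3/2+1/120}H^{-2}\leq R^{-3/4}$. It shows that the expectation of the average in (c) is bounded by a negative power of $R$. For fixed $(t,\alpha)$, Hoeffding's inequality shows that this average deviates from its expectation by more than $P^{-1/4}$ with probability at most $4e^{-\sqrt P/4}$. We apply this on a net of mesh $R^{-8}$ in $[-2T,2T]\times[0,2\pi]$, which has polynomially many points. The average and its expectation are $O(R^6)$-Lipschitz, so (c) follows.

Finally the variables $\Psi_{E_i}[b_0](0)$ are independent and bounded, so (d) follows from \eqref{mean} and Chebyshev's inequality.
\end{proof}

\subsection{The source and the wave that it excites}

Define
\begin{gather*}
\phi(x)=\big(1-(d-1)R^{-2}\big)\cos y+R^{-2}\sum_{j=1}^{d-1}\cos x'_j,\\
Y(\theta,x)=R^5\big(\phi(x)\cos\theta-1\big),\qquad G(v)=\chi(v/R)\cos v .
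\end{gather*}
Then $-\Delta\phi=\phi$, and all the derivatives of $G$ are bounded uniformly in $R$. The function $Y$ is even and invariant under translation by $(\pi,\dots,\pi)\in\T^{1+d}$. Modulo this translation, the set $\{Y\geq-4R\}$ is a bounded region in the variable $z=(R^2\theta,R^2y,Rx')$. There, Taylor's formula gives
\begin{equation}\label{lens}
Y=-\tfrac R2|z|^2+O(R^{-1}),
\end{equation}
with the same bound for all the $z$-derivatives of the error. In particular, all the derivatives of $Y$ of positive order in $(R^3\theta,R^3y,R^2x')=Rz$ are bounded on this set.

Let $m\in I_R$, and take the numbers given by Proposition \ref{prop-freq}. By the four square theorem there are $\eta_{ij}\in\Z^d$ with $|\eta_{ij}|^2=\lambda_{ij}$. For phases $\vartheta_{ij}$ to be chosen, put
$$
h(t,x)=2\gamma\sum_{i,j}\cos\psi_{ij},\qquad\psi_{ij}=\Om_{\lambda_{ij}}t+\eta_{ij}\cdot x+\vartheta_{ij},\qquad\gamma=R^{-1/J}.
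$$
Our choice of $P$ ensures that, for large $R$,
\begin{equation}\label{gamma}
\gamma(2PJ)^{J+1}\leq R^{-1/(2J)}.
\end{equation}
From now on, $Y+h$ stands for $Y(\Om_1t,x)+h(t,x)$.

\begin{proposition}\label{prop-w}
There are $L=L(A)$ and $c_1=c_1(k)\in(0,1]$ such that the following holds with
$$
\mu=\frac{L\,R^{-29/2}}{PT}.
$$
For large $R$ and $m\in I_R$, there are phases $\vartheta_{ij}$ and a smooth real function $w$ with $w(0)=0$ such that, for $0\leq t\leq T$,
\begin{gather}
\|w(t)+\mu\Dc[G(Y+h)](t)\|_R\lesssim\mu T,\label{W1}\\
\|w(t)\|_R\lesssim R^3,\qquad|w(t,x)|\lesssim\big(\delta(y)+R^{-1}\big)^{12},\label{W2}\\
\|w(t)\|_{L^\infty}\leq R^{-c_1}\quad\text{if }t\leq T-R^{-3/4},\qquad w(T,y_0,0)\geq A+2 .\label{W3}
\end{gather}
\end{proposition}

\begin{proof}
We call a term negligible if its contribution to $\Dc[G(Y+h)]$ is $O(T)$ in the norm $\|\cdot\|_R$ on $[0,T]$. Any forcing term of norm $O(1)$ is negligible.

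\medskip\noindent
\uline{{\em Expansion in the low modes}}. Expanding the cosines, we write
$$
h^\nu/\nu!=\gamma^\nu\sum_{|\ell|\leq\nu}c_{\nu,\ell}\,e^{\ic\ell\cdot\psi}.
$$
Here $c_{\nu,\ell}=c_{\nu,-\ell}\geq0$, $\sum_\ell c_{\nu,\ell}\leq(2PJ)^\nu$ and $c_{J,\one_i}=1$. By Taylor's formula, $G(Y+h)$ is the sum of
\begin{equation}\label{taylor}
\sum_{|\ell|\leq3dJ}G_\ell(\Om_1t,x)e^{\ic\ell\cdot\psi},\qquad G_\ell=\sum_{\nu\leq3dJ}c_{\nu,\ell}\gamma^\nu G^{(\nu)}(Y),
\end{equation}
and of a remainder. By \eqref{lens} and \eqref{gamma}, the remainder and its dilated derivatives are $O(R^{-3d/2})$. Its norm is $O(R^{d+1/2-3d/2})$, so it is negligible.

We have $G^{(\nu)}(v)=\Re\big(e^{\ic v}[(\ic+R^{-1}\partial)^\nu\chi](v/R)\big)$, $\ic^J=1$ and $\gamma^J=1/R$. Hence \eqref{gamma} gives
\begin{equation}\label{defZ}
G_{\one_i}=R^{-1}\Re Z,\qquad Z=e^{\ic Y}\tilde\chi(Y/R),\qquad\tilde\chi=\chi+O_\Sc(R^{-1/(2J)}),
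\end{equation}
where $\tilde\chi$ is supported in $(-3,3)$ and does not depend on $i$.

\medskip\noindent
\uline{{\em Non resonant terms}}. The function \eqref{taylor} is bounded, and its support in $x$ has measure $O(R^{-d-1})$. There are $O(M^{d/2})=O(R^{1/2})$ modes with $|a|^2\leq2M$. The projection on these modes therefore has norm $O(R^{d+1/2}R^{1/4}R^{-d-1})$, and it is negligible.

The rest of \eqref{taylor} is the sum over $\ell$, $n\in\Z$ and $|a|^2>2M$ of
\begin{equation}\label{terms}
\widehat{G_\ell}(n,a-\ell\cdot\eta)\,e^{\ic\ell\cdot\vartheta}\,e^{\ic(n\Om_1+\ell\cdot\Omb)t}\,e^{\ic a\cdot x}.
\end{equation}
By \eqref{lens} and \eqref{gamma}, $\sum_\ell|\widehat{G_\ell}(n,a-\ell\cdot\eta)|$ is bounded by any negative power of $\langle(n,a)/R^3\rangle$. So the terms with $\max(|n|,|a|)>R^4$ are negligible, and the sum of the norms of all the terms is $O(R^{6d})$.

Among the remaining terms, call resonant those with $(\ell,n)=\pm(\one_i,n_i)$ and $|a|^2=E_i$. For the other ones, (b) applied to $\pm(\ell,n)$ gives
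$$
|n\Om_1+\ell\cdot\Omb\mp\Om_{|a|^2}|\geq\tfrac14R^{-\kappa}.
$$
They contribute $O(R^{\kappa+6d})=O(T)$, and are negligible.

For the resonant terms we use (a). If $|\omega'-\omega|\leq T^{-2}$, $\omega\geq1$ and $t\leq T$, then
$$
\int_0^t\frac{\sin\omega(t-t')}\omega\,e^{\ic\omega't'}\,\dd t'=\frac{te^{\ic\omega t}}{2\ic\omega}+O(1).
$$
Put $\vartheta_i=\sum_j\vartheta_{ij}$ and $\eta_i=\sum_j\eta_{ij}$. Since $Z$ is even, the Fourier coefficients of $\Re Z$ are $\Re\widehat Z$. Up to an error $O(\mu T)$, we find that $-\mu\Dc[G(Y+h)]$ equals
\begin{equation}\label{secular}
\frac{\mu t}R\sum_i\Re\Big(\frac{\ic\,e^{\ic(\Om_{E_i}t+\vartheta_i)}}{\Om_{E_i}}\sum_{|a|^2=E_i}\big[\Re\widehat Z(n_i,a-\eta_i)\big]e^{\ic a\cdot x}\Big).
\end{equation}

\medskip\noindent
\uline{{\em Resonant terms}}. The integers $n_i$, $E_i$ and $\lambda_{ij}$ are even. So the coordinates of $(n_i,a-\eta_i)$ have an even sum, and the two halves of the support of $Z$ contribute equally to $\widehat Z$. For such a frequency $(n,l,p)$, put $\zeta=(n/R^3,l/R^3,p/R^2)$. The change of variable to $z$ has Jacobian $R^{-d-3}$, so \eqref{lens} and \eqref{defZ} give
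$$
\widehat Z(n,l,p)=\frac{2R^{-d-3}}{(2\pi)^{d+1}}\,e^{\ic R|\zeta|^2/2}\int_{\R^{d+1}}e^{-\ic R|z+\zeta|^2/2}\Big(\chi\big(\tfrac12|z|^2\big)+O_\Sc(R^{-1/(2J)})\Big)\dd z .
$$
The integral is $(2\pi/\ic R)^{(d+1)/2}$ times a Schr\"odinger evolution over a time of order $1/R$. This evolution changes a Schwartz function by $O_\Sc(1/R)$. Hence, for an absolute complex constant $c_d\neq0$,
\begin{equation}\label{Zhat}
\widehat Z(n,l,p)=c_d\,R^{-(3d+7)/2}\,e^{\ic R|\zeta|^2/2}\Big(\chi\big(\tfrac12|\zeta|^2\big)+O_\Sc(R^{-1/(2J)})\Big).
\end{equation}

We evaluate this at $(n_i,a-\eta_i)$, where $|a|^2=E_i$. Write $a=(\pm l(\xi),R^2\xi)$ with $l(\xi)=(E_i-R^4|\xi|^2)^{1/2}$. By the decay in \eqref{Zhat}, inserting the factor $\chi(R^{-1/100}|\xi|)$ in \eqref{secular} costs $O(\mu T)$. We have
$$
\sqrt{E_i}=y_0R^3+O(R^{19/10}),\qquad n_i\Om_1=\sqrt{E_i}+O(R^{1/2}),\qquad|\eta_i|\lesssim R^{1/2}.
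$$
On the support of the inserted factor, it follows that $l(\xi)=y_0R^3+O(R^{19/10})$ and
\begin{gather*}
\zeta=(y_0/\Om_1,\pm y_0,\xi)+O(R^{-1}),\\
y_0\big(\sqrt{E_i}-l(\xi)\big)=\frac{y_0R^4|\xi|^2}{\sqrt{E_i}+l(\xi)}=\frac R2|\xi|^2+O(R^{-1/20}).
\end{gather*}
With $\alpha_0=(1+\Om_1^{-2})/(2R^5)$, we deduce that
$$
\frac R2|\zeta|^2=\alpha_0E_i+y_0\Om_{E_i}-y_0\,l(\xi)+O(R^{-1/20}).
$$
All these errors obey the same bounds after differentiation in $\xi$. The phase is thus linear in $l$ on the sphere, which is the lens effect. Put
$$
\varphi_i=\arg c_d+\alpha_0E_i+y_0\Om_{E_i}.
$$
We have obtained
$$
\frac{\chi(R^{-1/100}|\xi|)}{\Om_{E_i}}\,\widehat Z(n_i,a-\eta_i)=\frac{|c_d|}{y_0}\,R^{-(3d+13)/2}\,e^{\ic\varphi_i-\ic y_0l(\xi)}\,b_{i,\pm}(\xi),
$$
where $b_{i,\pm}=b_0+O_\Sc(R^{-1/(2J)})$. Neither $\varphi_i$ nor $b_{i,\pm}$ depends on the $\vartheta_{ij}$, and we choose these so that $\vartheta_i=-\frac\pi2-\varphi_i-\Om_{E_i}T$.

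The cutoff in the definition of $\Psi_{E_i}$ equals $1$ at $l(\xi)$ and vanishes for negative $l$. The powers of $R$ cancel, since $-\frac{29}2-1-\frac{3d+13}2+2d-5=0$. So \eqref{secular}, with the inserted factor, is the function
\begin{multline*}
w(t,x)=\frac{L|c_d|}{2y_0}\,\frac tT\,\frac1P\,\Re\sum_{i,\pm}e^{\ic\Om_{E_i}(t-T)}\Big(\Psi_{E_i}[b_{i,\pm}](\pm y-y_0,x')\\
+e^{-2\ic\varphi_i}\,\Psi_{E_i}[\overline{b_{i,\pm}}](\pm y+y_0,x')\Big).
\end{multline*}
This proves \eqref{W1}, and \eqref{W2} follows from Lemma \ref{lem-theta}.

\medskip\noindent
\uline{{\em Size of $w$}}. By Lemma \ref{lem-theta}, replacing every $b_{i,\pm}$ by $b_0$ changes $w$ by $O(R^{-1/(2J)})$ in $L^\infty$. By \eqref{circle}, \eqref{theta} and (c), we have
$$
\Big\|\frac1P\sum_ie^{\ic(\tau\Om_{E_i}+\alpha E_i)}\Psi_{E_i}[b_0]\Big\|_{L^\infty}\lesssim R^{-c}\qquad\text{for }R^{-3/4}\leq|\tau|\leq2T,\ \alpha\in\R .
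$$
In the formula for $w$, the terms without $\varphi_i$ are of this form with $\tau=t-T$. The terms with $\varphi_i$ are of this form with $\tau=t-T-2y_0$, so they are small on the whole of $[0,T]$. This gives the first part of \eqref{W3}, for any $c_1<\min(c,1/(2J))$.

At the point $(T,y_0,0)$ there remain the terms $\Psi_{E_i}[b_0](0)$ and $\Psi_{E_i}[b_0](-2y_0,0)$. The latter are $O(R^{-12})$ by \eqref{theta}. By (d),
$$
w(T,y_0,0)\geq\frac{L|c_d|c_0}{2y_0}-o(1),
$$
which exceeds $A+2$ for a suitable $L=L(A)$.
\end{proof}

\section{Proof of the main Theorem}

We now prove Theorem \ref{main}. Given a small $\eps$, define $R$ by $\eps=R^{-c_1/8}$. Then $\eps^2\geq R^{-1/4}$, and $T=\eps^{-r}$ with $r=8(\kappa+6k+1)/c_1$. We take $I'=I_R$ and
$$
g(u)=\mu\,G\big(R^5(\eps^{-2}u-1)\big).
$$
This function does not depend on $m$. It is supported in $|\eps^{-2}u-1|\leq3R^{-4}$, and $\|g\|_{\mathcal C^k}\lesssim\mu R^{6k}\leq1/R$. So $g$ and $I'$ are as required.

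For $m\in I'$, consider the solution of the linear equation
$$
U(t,x)=\eps^2\big(\phi(x)\cos\Om_1t+R^{-5}h(t,x)\big).
$$
Its data are trigonometric polynomials, whose norm in $H^k\times H^{k-1}$ is
$$
\lesssim\eps^2\big(1+R^{-5}\gamma PJM^{k/2}\big)\lesssim\eps^2 .
$$
Let $u$ be the solution of \eqref{nlw} with $f=f_0+g$ and with the same data as $U$. For small $\eps$ we have $f(U)=g(U)=\mu G(Y+h)$. Write $u=U+w+v$. Then $v(0)=0$, and Duhamel's formula reads
\begin{equation}\label{eqv}
v=v_0-\Dc\big[f(U+w+v)-f(U)\big],\qquad\|v_0(t)\|_R\lesssim\mu T\lesssim R^{-29/2},
\end{equation}
by \eqref{W1}. The solution exists as long as $v$ remains bounded. Put $T_1=T-R^{-3/4}$.

\medskip\noindent
\uline{{\em Control during the transfer}}. Assume that $\|v\|_R\leq R^{-6}$ on an interval $[0,t]$ with $t\leq T_1$. By \eqref{W3}, $u$ is then uniformly small, and $f_0(u)=0$.

We first check that $g$ sees $w$ only where $w$ is very small. Suppose that $\delta=\delta(y)\geq1/R$. The definition of $\phi$ gives $U\leq\eps^2(1-\delta^2/3+R^{-5})$. By \eqref{W2} and \eqref{W3},
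$$
|w|\lesssim\min(R^{-c_1},\delta^{12})\leq R^{-5c_1/6}\delta^2,\qquad|v|\lesssim R^{-4}\delta^2 .
$$
Since $\eps^2=R^{-c_1/4}$, it follows that $U+|w|+|v|\leq\eps^2(1-\delta^2/4)$, which lies below the support of $g$. Therefore, on the whole torus,
$$
g(U+w+v)=g(U+\tilde w+v),\qquad\tilde w=\chi(R\delta(y))\,w .
$$
By \eqref{W2}, $\|\tilde w\|_{L^\infty}\lesssim R^{-12}$ and $\|\tilde w\|_R\lesssim R^3$. So $V=R^5\eps^{-2}(\tilde w+v)$ satisfies $\|V\|_{L^\infty}\leq1$ and $\|V\|_R\lesssim R^{33/4}$.

For $|V|\leq1$, the function $F(x,V)=G(Y+h+V)-G(Y+h)$ is supported in $\{Y\geq-4R\}$, where the dilated derivatives of $Y+h$ are bounded. Lemma \ref{lem-norm}(ii) gives
\begin{equation}\label{long}
\int_0^t\|f(u)-f(U)\|_R\,\dd t'\lesssim\mu TR^{33/4}\lesssim R^{-25/4}.
\end{equation}
By \eqref{eqv}, $\|v\|_R\lesssim R^{-25/4}$ on $[0,t]$, which improves our assumption. By continuity, $u$ exists on $[0,T_1]$ and \eqref{long} holds with $t=T_1$.

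\medskip\noindent
\uline{{\em Control during the focusing}}. Assume now that $\|v\|_{L^\infty}\leq1$ and $\|v\|_R\leq R^3$ on $[T_1,t]$, with $t\leq T$. By \eqref{W2}, $w+v$ is bounded uniformly in $R$. The dilated derivatives of $U$ are bounded. So are the derivatives of $f_0+g$ up to order $d+1\leq k$ on bounded sets. Lemma \ref{lem-norm}(ii) therefore gives
$$
\|f(u)-f(U)\|_R\lesssim\|w+v\|_R\lesssim R^3\qquad\text{on }[T_1,t].
$$
This interval has length at most $R^{-3/4}$. We split the integral in \eqref{eqv} at $T_1$, and use \eqref{long} and Lemma \ref{lem-norm}(i). We obtain
$$
\|v(t)\|_R\lesssim R^{9/4},\qquad\|v(t)\|_{L^\infty}\lesssim R^{-25/4}+R^{-3/4}R^{-5/2}R^3\lesssim R^{-1/4}.
$$
Both assumptions are improved, so $u$ exists on $[0,T]$ and these bounds hold at $t=T$. Finally, by \eqref{W3},
$$
u(T,y_0,0)\geq A+2-O(\eps^2)-O(R^{-1/4})>A .
$$
This completes the proof of Theorem \ref{main}. \qed

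\end{document}
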